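# Poisson Boundaries of Lamplighter Groups: A Sharp Condition on the Number of Switches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the final lamp configuration is the Poisson boundary of a generating random walk on a lamplighter group whenever the base walk is transient and the number of switches in one step has finite mean. The entropy may be infinite, and neither the jumps of the lamplighter nor the distances to the switched lamps are restricted. The condition is sharp, already when the base walk is lazy simple random walk on $\mathbb Z^d$ ($d\ge3$).

## 1. Introduction

Let $\mu$ be a probability measure on a countable group $\Gamma$. The $\mu$-walk starts at the identity and is multiplied on the right by independent increments of law $\mu$. Its long-term behavior is recorded by the $\sigma$-field $\mathcal I$ of shift-invariant events, which also describes the bounded harmonic functions. An equivariant function of the path that generates $\mathcal I$ mod 0 gives the *Poisson boundary*.

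We study this boundary for $\Gamma=L\wr\Lambda$, with lamp group $L$ and base group $\Lambda$. Their identities are denoted $\mathsf{id}$ and $o$. For a configuration $\phi\in L^\Lambda$, put $\operatorname{lit}\phi:=\{z:\phi(z)\ne\mathsf{id}\}$ and $(x\phi)(z):=\phi(x^{-1}z)$. The elements of $L\wr\Lambda$ are the pairs $(\phi,x)$ with $\operatorname{lit}\phi$ finite and $x\in\Lambda$, multiplied by
$$(\phi,x)(\psi,y)=(\phi\cdot(x\psi),\,xy).$$
Write $\widehat X_t=(\Phi_t,X_t)$ for the walk, $\widehat Y_t=(\Psi_t,Y_t)$ for its increments, and $\mu_{\rm base}$ for the law of $Y_1$. If each lamp changes only finitely often, then there is a final configuration, $\Phi_\infty$.

Kaimanovich and Vershik (1983) asked whether $\Phi_\infty$ gives the Poisson boundary for finitely supported walks on $\mathbb Z_2\wr\mathbb Z^d$ with transient base. Kaimanovich (2001) proved this for walks with drift, Erschler (2011) for $d\ge5$, and Lyons and Peres (2021) for $d\ge3$. The main theorem of Lyons and Peres covers every finite $L$, finitely generated $\Lambda$, and generating $\mu$ with transient base, under two hypotheses: $\mu$ has finite entropy, and a step changes lamps only within a bounded distance of the lamplighter.

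We remove both hypotheses at once. Let $L$ be finitely generated, with word length $|\cdot|$, and call
$$\|\psi\|:=\sum_{z\in\Lambda}|\psi(z)|$$
the *number of switches* in $\psi$. For finite $L$, one may take $\|\psi\|=|\operatorname{lit}\psi|$.

**Theorem 1.1.** *Let $L$ be a nontrivial finitely generated group and $\Lambda$ be a countable group. Let $\mu$ be a probability measure whose support generates $L\wr\Lambda$ as a group. If the base walk is transient and*
$$\mathbf E\|\Psi_1\|<\infty,\tag{1.1}$$
*then the Poisson boundary is $L^\Lambda$ with the law of $\Phi_\infty$.*

In place of generation, the proof uses only that
$$\text{the group }\Gamma_\mu\text{ generated by }\operatorname{supp}\mu\text{ contains some }(\psi,o)\text{ with }\operatorname{lit}\psi\neq\varnothing.\tag{1.2}$$
When (1.2) fails, the walk is isomorphic to its base walk.

No weaker bound on the tail of the number of switches can replace (1.1), even on the original groups and even if $\Phi_\infty$ is assumed to exist.

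**Theorem 1.2.** *Let $d\ge3$, and let $N$ be any positive integer-valued random variable with infinite mean. There is a symmetric $\mu$ whose support generates $\mathbb Z_2\wr\mathbb Z^d$ such that the base walk is a lazy simple random walk, $\|\Psi_1\|$ is stochastically dominated by $N$, and $\Phi_\infty$ exists a.s., but $\Phi_\infty$ does not generate $\mathcal I$.*

The strongest earlier results are due to Frisch and Silva (2023). For countable $L$ and $\Lambda$, they showed that if $\mu$ has finite entropy and $\Phi_\infty$ exists, then $\Phi_\infty$ and the boundary of the base walk together give the Poisson boundary. For finitely generated groups with transient base, they showed that $\Phi_\infty$ alone suffices under a finite first moment in the word metric of $L\wr\Lambda$ and a semigroup version of (1.2). Theorem 1.1 contains this second result. It complements the first, which allows (1.1) to fail but needs finite entropy.

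All of these proofs rest on the conditional entropy criterion of Kaimanovich (2000), which is unavailable when the entropy is infinite. In that regime, nontrivial boundaries have been identified for certain measures on free semigroups (Forghani and Tiozzo, 2019) and for specially constructed measures on ICC groups (Erschler and Kaimanovich, 2023). Chawla and Frisch (2025) showed that sampling a walk at randomized stopping times can enlarge its boundary. Their theorem already implies that the existence of $\Phi_\infty$ is not enough to make it the Poisson boundary. Theorems 1.1 and 1.2 locate the threshold.

Our method is to estimate a mutual information. We choose a finite set $V\subset\Lambda$ in which the walk spends a long expected time, $n$. We cut the path into common pieces inside $V$ and remaining pieces, and we forget how the two kinds are joined. If $\Phi_\infty$ does not generate $\mathcal I$, then, given $\Phi_\infty$, the two collections share information of order $n$. We show that they share much less. The joining may have entropy far greater than $n$, but the requirement that the pieces form one path is a determinant of low rank, and so it transmits little information.

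Three ingredients have antecedents elsewhere. The choice of $V$ is suggested by the recurrence of random walk traces (Benjamini, Gurel-Gurevich, and Lyons, 2007; Benjamini and Hermon, 2020). The description of a path by stacks and last exits goes back to van Aardenne-Ehrenfest and de Bruijn (1951), and was applied to exchangeable events by James, Lyons, and Peres (2008). The low rank of connectivity constraints was found by Raz and Spieker (1995), and determinants were used to exploit it by Bodlaender, Cygan, Kratsch, and Nederlof (2015).

Section 2 contains four general lemmas. We construct $V$ in Section 3 and the pieces in Section 4. Theorem 1.1 is proved in Section 5. In Section 6, we prove Theorem 1.2 and show that, for infinite $L$, one cannot replace $\|\Psi_1\|$ by $|\operatorname{lit}\Psi_1|$.

## 2. Preliminaries

Until Section 6, we assume transience, (1.1), and (1.2). The *reversed walk*, whose increments have the law of $\widehat Y_1^{-1}$, satisfies the same assumptions. The projection $\Lambda_\mu$ of $\Gamma_\mu$ is infinite by transience. Let $\mathcal F_t:=\sigma(\widehat Y_1,\dots,\widehat Y_t)$. The letters $C,c$ denote positive constants that may change from line to line.

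Step $t$ goes from $X_{t-1}$ to $X_t$ and *touches* the sites in $T_t:=X_{t-1}\operatorname{lit}\Psi_t$. Put
$$q(v):=\mathbf P[v\in\operatorname{lit}\Psi_1],\qquad G(x):=\sum_{t\ge0}\mathbf P[X_t=x]\le G(o).$$
For a function $f$ on $\Lambda$ and a set $B$, write $f(B):=\sum_{x\in B}f(x)$. By (1.1), $q$ is summable. The expected number of steps that touch $z$ is $\sum_vq(v)G(zv^{-1})<\infty$, so $\Phi_\infty$ exists a.s.

**Lemma 2.1.** *For every $\beta>0$, there is a finite $K_0\subset\Lambda$ such that the restriction of $\Phi_\infty$ to $K_0$ takes no value with probability greater than $\beta$.*

*Proof.* The law of $\Phi_\infty$ is $\mu$-stationary for the action $(\psi,x)\phi:=\psi\cdot(x\phi)$. If it had atoms, those of greatest mass would form a finite $\Gamma_\mu$-invariant set. But the elements of $\Gamma_\mu$ of the form $(\psi,o)$ act freely. There are infinitely many of them, since conjugation by an element over $x$ replaces $\operatorname{lit}\psi$ by $x\operatorname{lit}\psi$. Hence there are no atoms, and the probability that two independent copies of $\Phi_\infty$ agree on $K_0$ tends to $0$ as $K_0\uparrow\Lambda$. ∎

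**Lemma 2.2.** *At least one of the following holds:*

(a) *some finite subset of $\operatorname{supp}\mu_{\rm base}$ generates a group of exponential growth;*

(b) *two words of equal length in $\operatorname{supp}\mu$ have products $(\psi,y)$ and $(\psi',y)$ with $\psi\ne\psi'$.*

*Proof.* Suppose that both fail. Let $\Sigma\subset\Gamma\times\mathbb Z$ be the monoid generated by $\operatorname{supp}\mu\times\{1\}$. Its projection to $\Lambda\times\mathbb Z$ is injective. Given $\alpha,\beta\in\Sigma$, subexponential growth therefore yields two distinct words of equal length in $\alpha,\beta$ with the same product. Cancelling their common prefix gives $\alpha\Sigma\cap\beta\Sigma\ne\varnothing$. Thus $\Sigma\Sigma^{-1}$ is a group, and the projection is injective on it as well.

Take $(\psi,o)$ as in (1.2), and $\gamma\in\Gamma_\mu$ over some $x$ with $x\operatorname{lit}\psi\ne\operatorname{lit}\psi$. Lift both to $\Sigma\Sigma^{-1}$. Their commutator is nontrivial and projects to $(o,0)$, a contradiction. ∎

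We write $H$, $I$, and $\operatorname{KL}$ for entropy, mutual information, and relative entropy.

**Lemma 2.3.** *Let $\mathsf A,\mathsf B,\mathsf D$ be random variables on a standard Borel space, with $\mathsf A$ discrete, and let $P,Q$ be probability measures on that space. Suppose that for $Q$-a.e. value $d$ of $\mathsf D$, the functions $b\mapsto Q[\mathsf A=a\mid \mathsf B=b,\mathsf D=d]$ span a space of dimension at most $r(d)$. Then*
$$I_P(\mathsf A;\mathsf B\mid\mathsf D)\le2\operatorname{KL}(P\|Q)+\mathbf E_P\log r(\mathsf D).$$

*Proof.* First work under $Q$ conditioned on $\mathsf D=d$. Let $f_a:=Q(a\mid\mathsf B)/\sqrt{Q(a)}$. For any unit vector $e$ in the span of the $f_a$ in $L^2$,
$$\sum_a\langle f_a,e\rangle^2=\big\|\mathbf E[e\mid\mathsf A]\big\|_2^2\le1.$$
Summing over an orthonormal basis gives $\sum_a\|f_a\|_2^2\le r(d)$. In other words, $\rho:=Q(\mathsf A\mid\mathsf B,\mathsf D)/Q(\mathsf A\mid\mathsf D)$ satisfies $\mathbf E_Q[\rho/r(\mathsf D)]\le1$. Now
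$$I_P(\mathsf A;\mathsf B\mid\mathsf D)\le\mathbf E_P\log\frac{P(\mathsf A\mid\mathsf B,\mathsf D)}{Q(\mathsf A\mid\mathsf D)}\le\operatorname{KL}(P\|Q)+\mathbf E_P\log\rho .$$
Apply the inequality $\mathbf E_P\log g\le\operatorname{KL}(P\|Q)+\log\mathbf E_Qg$ to $g=\rho/r(\mathsf D)$. ∎

**Lemma 2.4.** *Consider a finite directed multigraph on $\mathcal X\sqcup\mathcal Y\sqcup\{\partial\}$ without isolated vertices. One edge goes from $\mathcal Y$ to $\partial$, and all others join $\mathcal X$ and $\mathcal Y$. In-degree equals out-degree on $\mathcal X\cup\mathcal Y$, except that one vertex $x_0\in\mathcal X$ has one extra outgoing edge. Order the outgoing edges at each vertex, and walk from $x_0$, always taking the first unused edge. For $x\in\mathcal X$ and $y\in\mathcal Y$, let $N(x,y)$ indicate that the last edge from $x$ leads to $y$, and define $N'(y,x)$ likewise. Then the indicator that the walk uses every edge is*
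$$\det(\mathrm{Id}-NN')=\sum_{\substack{R\subseteq\mathcal X,\ R'\subseteq\mathcal Y\\|R|=|R'|}}(-1)^{|R|}\det N_{R,R'}\,\det N'_{R',R}.$$

*Proof.* The walk can stop only at $\partial$. If it uses every edge, then the times of last departure increase along last edges, so these edges contain no cycle. Otherwise, the unused edges form a nonempty balanced graph. The last edge from each of its vertices is unused, so the last edges contain a cycle. In the first case $NN'$ is nilpotent, and in the second it has eigenvalue $1$. The displayed identity follows by expanding in principal minors and applying the Cauchy–Binet formula. ∎

## 3. Level Sets of the Green Function

We need sets that the base walk exits rarely compared with the time it spends in them. Write $p(x,y):=\mu_{\rm base}(x^{-1}y)$ and $G_r(x):=\sum_tr^t\,\mathbf P[X_t=x]$ for $0<r\le1$.

**Lemma 3.1.** *Let $f=G_r$, and suppose that $V_\lambda:=\{f>\lambda\}$ is finite for all $\lambda>0$, as is automatic for $r<1$. Put*
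$$n(\lambda):=f(V_\lambda),\qquad b(\lambda):=\sum_{x\in V_\lambda}f(x)p(x,V_\lambda^c).$$
*If $n(\lambda_*)\ge216$, then $b(\lambda)\le3n(\lambda)^{2/3}$ for some $\lambda\in[\lambda_*/2,\lambda_*]$.*

*Proof.* Sum $f(y)\le\mathbf 1_{\{o\}}(y)+\sum_xf(x)p(x,y)$ over $y\in V_\lambda$. Since $p$ is doubly stochastic, we get
$$b(\lambda)\le1+\lambda\sum_{x\notin V_\lambda}p(x,V_\lambda)=1+\lambda\sum_{x\in V_\lambda}p(x,V_\lambda^c).$$
That is, $\sum_{x\in V_\lambda}(f(x)-\lambda)p(x,V_\lambda^c)\le1$. For $\theta>0$, we have $f\le(1+1/\theta)(f-\lambda)$ on $V_{(1+\theta)\lambda}$. Therefore
$$b(\lambda)\le n(\lambda)-n((1+\theta)\lambda)+1+1/\theta.\tag{3.1}$$

Suppose that the conclusion fails. Put $\lambda_0:=\lambda_*/2$, $n_j:=n(\lambda_j)$, and $\lambda_{j+1}:=(1+n_j^{-2/3})\lambda_j$. While $\lambda_j\le\lambda_*$, (3.1) gives $n_j-n_{j+1}\ge n_j^{2/3}$. There is thus a last $k$ with $\lambda_k\le\lambda_*$, and
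$$\log2\le\sum_{j\le k}n_j^{-2/3}\le n_k^{-2/3}+\sum_{j<k}\frac{n_j-n_{j+1}}{n_j^{4/3}}\le n_k^{-2/3}+3n_k^{-1/3}\le\frac1{36}+\frac12,$$
which is false. ∎

**Lemma 3.2.** *In case (a) of Lemma 2.2, every $a:\Lambda\to[0,1]$ satisfies $\sum_xa(x)G(x)\le C\,a(\Lambda)^{12/13}$.*

*Proof.* By the isoperimetric inequality of Coulhon and Saloff-Coste (1993), a finite set $B$ in a Cayley graph of at least quartic growth has at least $c|B|^{3/4}$ boundary edges. Applying this in each left coset of the subgroup in (a) gives $\sum_{x\in B}p(x,B^c)\ge c|B|^{3/4}$ for all finite $B\subset\Lambda$.

Let $r<1$ and $\lambda_*\le1$. Either $|V_{\lambda_*}|\le216/\lambda_*$, or Lemma 3.1 gives $V\supseteq V_{\lambda_*}$ with $c\lambda_*|V|^{3/4}\le3(G(o)|V|)^{2/3}$. Letting $r\uparrow1$, we obtain $|\{G>\lambda_*\}|\le C\lambda_*^{-12}$. Hence $\sum aG\le\lambda_*a(\Lambda)+C\lambda_*^{-12}$. Take $\lambda_*=a(\Lambda)^{-1/13}$ if $a(\Lambda)\ge1$, and use $G\le G(o)$ otherwise. ∎

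**Lemma 3.3.** *There is a sequence of finite sets $V\ni o$ along which $n:=G(V)\to\infty$ and:*

(i) *the expected number $b$ of exits from $V$ is at most $Cn^{2/3}$;*

(ii) *$G(B)\le Cn$ whenever $|B|\le|V|$;*

(iii) *$G(Vv\setminus V)=o(n)$ for each $v\in\Lambda$.*

*Proof.* If all the sets $\{G>\lambda\}$ with $\lambda>0$ are finite, apply Lemma 3.1 with $r=1$ and $\lambda_*\to0$. Otherwise, fix $\lambda_*>0$ with $\{G>\lambda_*\}$ infinite and apply it with $r\uparrow1$. In the latter case, $\lambda_*/2\le G_r\le G\le G(o)$ on the resulting sets.

In both cases, $n\to\infty$ and (i) holds. Also $o\in V$, because $G_r$ is largest at $o$. Moreover, for the chosen level $\lambda$, we have $G>\lambda$ on $V$ and $G\le C\lambda$ off $V$. This gives (ii).

For $v\in\operatorname{supp}\mu_{\rm base}$, we have $\lambda|Vv\setminus V|\,\mu_{\rm base}(v)\le b$. The function $v\mapsto|Vv\setminus V|$ is symmetric and subadditive, so $G(Vv\setminus V)=O(b)$ for each $v\in\Lambda_\mu$. For other $v$, we have $G(Vv)=0$. ∎

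From now on, $V$ runs through this sequence. Terms $o(n)$ are taken with all other parameters fixed. Call step $t$ *inner* if $X_{t-1}\in V$, so that the expected number of inner steps is $n$. Put $G^{\ge R}(x):=\sum_{t\ge R}\mathbf P[X_t=x]$.

**Lemma 3.4.**

(i) *For fixed $R$, the expected number of inner steps $t$ such that $t\le R$, or such that some step within $R$ of $t$ is not inner, is $o(n)$.*

(ii) *For finite $K$, the expected number of touches of sites in $VK$ by steps that are not inner is $o(n)$.*

(iii) *For each $\epsilon>0$, there is $\epsilon'>0$ such that every random set $\mathcal S$ of inner steps with $\mathbf E|\mathcal S|\le\epsilon'n$ satisfies $\mathbf E\sum_{t\in\mathcal S}(1+\|\Psi_t\|)\le\epsilon n$.*

(iv) *There are numbers $\epsilon_R(v)\le C$, tending to $0$ as $R\to\infty$ for each $v$, such that*
$$\mathbf E\,\big|\{(t,u):t\le u-R,\ X_u\in V,\ X_uv\in T_t\}\big|\le\epsilon_R(v)\,n.$$

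*Proof.* Each maximal run of inner steps ends in an exit, so the expectation in (i) is at most $2Rb$. The one in (ii) is at most $\sum_{\kappa\in K}\sum_vq(v)G(V\kappa v^{-1}\setminus V)$, which is $o(n)$ by Lemma 3.3 and dominated convergence. The sum in (iii) has expectation at most $(1+a)\mathbf E|\mathcal S|+n\,\mathbf E\big[\|\Psi_1\|;\|\Psi_1\|>a\big]$ for every $a>0$. By the Markov property, the expectation in (iv) equals
$$\mathbf E\sum_{v'\in\operatorname{lit}\Psi_1}G(Vvv'^{-1})\,G^{\ge R}(Y_1^{-1}v'v^{-1}).$$
Use Lemma 3.3(ii) and dominated convergence. ∎

## 4. Lit Lamps Along the Path

We shall cut the path only at sites that can be seen in $\Phi_\infty$. Given a finite $K_0\subset\Lambda$, define the set of sites *marked* by a configuration $\phi$ to be
$$M(\phi):=\{x:xK_0\cap\operatorname{lit}\phi\ne\varnothing\}.$$
Our first lemma says that a large part of the range is unlikely to be nearly unmarked, whatever the initial lamps. In case (b), we exchange two words with the same projection, a device also used by Erschler (2004) and Frisch and Silva (2023).

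**Lemma 4.1.** *For every sufficiently large finite $K_0$, there are $C,c>0$ with the following property. Let $\phi_0\in L^\Lambda$, $a:\Lambda\to[0,1]$, and $1\le J\le\infty$, where $J$ is finite or $a$ has finite support. Put $M:=M(\phi_0\Phi_\infty)$ and $\mathcal R:=\{X_u:u<J\}$. Then*
$$\mathbf P\big[a(\mathcal R)\ge w,\ a(\mathcal R\cap M)\le1\big]\le Cw^{-c}\qquad(w>0).\tag{4.1}$$
*Also, for finite $J$,*
$$\mathbf P[\mathcal R\cap M=\varnothing]\le CJ^{-c}.\tag{4.2}$$

*Proof.* The expected total time spent at the first $\lfloor\sqrt J\rfloor$ distinct sites is at most $G(o)\sqrt J$. Hence $\mathbf P[|\mathcal R|<\sqrt J]\le G(o)/\sqrt J$, and (4.2) follows from (4.1) with $a\equiv1$. For (4.1), we may assume that $w$ is large. We treat the two cases of Lemma 2.2 separately.

*Case (a).* Take $K_0$ from Lemma 2.1 with $\beta=1/8$. Given the past at the first visit to a site, that site lies outside $M$ with probability at most $1/8$.

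Say that a step *disturbs* $x$ if it touches $xK_0$. Suppose that a set of $a$-weight $w'$ is determined at a stopping time. By Lemma 3.2 and the summability of $q$, the conditional expected weight of its sites that are disturbed later is at most
$$C(w')^{12/13}.\tag{4.3}$$

Call $x\in\mathcal R$ *active* at time $t$ if it has been visited by then and lies in $M(\phi_0\Phi_t)$. Put $w_0:=\sqrt w$. Let $\sigma_j$ be the first time at which the visited part of $\mathcal R$ has weight at least $jw_0$. The sites of $\mathcal R$ first visited in $(\sigma_{j-1},\sigma_j]$ have weight at most $w_0+1$, and at least $w_0-1$ if $\sigma_j<\infty$. Any of them that is inactive at $\sigma_j$ either lies outside $M$ or is disturbed later.

Thus, given $\mathcal F_{\sigma_{j-1}}$, the probability that $\sigma_j<\infty$ and the active weight at $\sigma_j$ is less than $w_0/2$ is at most
$$\frac{(w_0+1)/8+C(w_0+1)^{12/13}}{w_0/2-1}\le\frac12.$$
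So, outside an event of probability $2^{-\lfloor w_0\rfloor}$, the inequality $a(\mathcal R)\ge w$ implies that the active weight reaches $w_0/2$ at some time. Stop at the first such time. For $a(\mathcal R\cap M)\le1$ to hold, all but weight $1$ of the active sites must later be disturbed. By (4.3), this has probability at most $Cw_0^{-1/13}$.

*Case (b).* Let the two words have length $\ell_0$. Let $K_0$ contain a site $\kappa$ with $\psi(\kappa)\ne\psi'(\kappa)$, and put $K_1:=\operatorname{lit}\psi\cup\operatorname{lit}\psi'$. If $a(\mathcal R)\ge w$, then for some residue $r$ modulo $\ell_0$, the set $\mathcal R_r:=\{X_u:u<J,\ u\equiv r\}$ has weight at least $w/\ell_0$.

Fix $r$, and divide time into segments starting at the times $u\equiv r$. Generate each segment as follows. With a fixed small probability $p_0$ it is *free*, and a fair coin selects one of our two words. Otherwise it is drawn from the complementary law. The set $\mathcal R_r$ does not depend on the coins.

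Let $\mathcal R'$ consist of the sites of $\mathcal R_r$ from which the first segment started is free. As sites are discovered, $\exp\big(p_0a(\mathcal R_r)/2-a(\mathcal R')\big)$ evolves as a supermartingale. Therefore
$$\mathbf P\big[a(\mathcal R_r)\ge w/\ell_0,\ a(\mathcal R')<p_0w/(4\ell_0)\big]\le e^{-cw}.$$

Condition on everything except the coins. By greedy coloring, choose $\mathcal R''\subseteq\mathcal R'$ of weight at least $a(\mathcal R')/|K_1|^2$ such that the sets $xK_1$ ($x\in\mathcal R''$) are disjoint. Condition also on all coins except those of the first segments from $\mathcal R''$. For $x\in\mathcal R''$, the final lamp at $x\kappa$ now depends only on the coin of $x$, and its two possible values differ. These lamps are therefore lit independently, each with probability at least $1/2$. The conditional expectation of $e^{-a(\mathcal R''\cap M)}$ is at most $e^{-a(\mathcal R'')/4}$, and (4.1) follows. ∎

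Fix $K_0$ large enough for Lemma 4.1 to hold for both the walk and the reversed walk. Constants $C,c$ may depend on $\mu$ and $K_0$, but not on the parameters introduced below.

Put $A(\phi):=(M(\phi)\cap V)\cup\{o\}$. The elements of $A:=A(\Phi_\infty)$ are the *anchors*. By Lemma 3.3(ii),
$$\mathbf E|A|\le1+\sum_{\kappa\in K_0}\sum_vq(v)G(V\kappa v^{-1})\le Cn.\tag{4.4}$$
A time $u$ with $X_u\in A$ is an *anchor time*. These times cut the path into finitely many *excursions*, the last of which is infinite.

**Lemma 4.2.** *Let $\mathcal S_J$ be the set of inner steps $t$ with no anchor time in $[t-J,t-1]$. Then*
$$\mathbf E\sum_{t\in\mathcal S_J}(1+\|\Psi_t\|)\le CJ^{-c}n+o(n).$$

*Proof.* Fix $R>J$. Discard the steps counted in Lemma 3.4(i). Discard also those $t$ for which a step $s\le t-R$ touches $X_uK_0$ for some $u\in[t-J,t-1]$. By Lemma 3.4(iii) and (iv), the discarded steps contribute an arbitrarily small multiple of $n$ when $R$, and then $n$, is large.

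For every remaining $t\in\mathcal S_J$, we have $X_{t-R}\in V$, and the configuration produced by the steps after time $t-R$ marks none of $X_{t-J},\dots,X_{t-1}$. These $t$ therefore contribute at most
$$n\,\mathbf E\big[1+\|\Psi_R\|;\ X_{R-J},\dots,X_{R-1}\notin M(\Phi_\infty)\big].$$

View the path from time $R-1$. Its past is a reversed walk $(\check\Phi_j,\check X_j)$. Its future is an independent $\mu$-walk, with first lamp increment $\Psi_1'$ and final configuration $\Phi'_\infty$. Since $X_{R-1}^{-1}\Phi_\infty=\check\Phi_{R-1}^{-1}\Phi'_\infty$, the last expectation converges as $R\to\infty$ to
$$\mathbf E\big[1+\|\Psi'_1\|;\ \check X_0,\dots,\check X_{J-1}\notin M\big((\Phi'_\infty)^{-1}\check\Phi_\infty\big)\big].$$
Condition on the future and apply (4.2) to the reversed walk. ∎

Call a site *shared* if two different excursions touch it. A shared site may end up unlit, and so be invisible in $\Phi_\infty$. We show that it can nevertheless be located from the anchors at small cost. Put
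$$q_J(v):=\mathbf P[v\in T_1\cup\dots\cup T_J],\qquad U(z):=\sum_{J\ge1}J^{-3}\sum_{x\in A}q_J(x^{-1}z).$$
Since $q_J(\Lambda)\le CJ$, we have $U(\Lambda)\le C|A|$.

**Lemma 4.3.** *For finite $K$ and $0<\eta\le1$, the expected number of shared sites $z\in VK$ with $U(z)\le\eta$ is at most $C\eta^cn+o(n)$.*

*Proof.* By Lemma 3.4(ii), we need count only sites touched solely by inner steps. Let steps $s<t$ from different excursions touch such a site $z$. Let $u\in[s,t-1]$ be the last anchor time before $t$. Put $J:=\lceil\eta^{-1/6}\rceil$ and $\eta':=J^3\eta\le8\sqrt\eta$. Lemma 4.2 bounds the number of sites for which $t-u>J$.

For the others, fix an inner step $s$, condition on $\mathcal F_s$, and fix $z\in T_s$. Define
$$f(x):=q_J(x^{-1}z)\,\mathbf 1\big[x\in V,\ q_J(x^{-1}z)\le\eta'\big].$$
If $U(z)\le\eta$, then $f(A)\le\eta'$, and $f(x)=q_J(x^{-1}z)$ for every anchor $x$.

List the distinct sites visited from time $s$ on as $y_1,y_2,\dots$, and call $y_i$ *early* if $f(y_1)+\dots+f(y_i)\le\sqrt{\eta'}$. By (4.1) with $a=f/\eta'$, the probability that $f(A)\le\eta'$ and some $y_i$ is not early is at most $C\eta^c$.

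If all are early, then there is a time $u\ge s$ at which $X_u$ is early, $f(X_u)>0$, and one of the next $J$ steps touches $z$. The expected number of such times is
$$\mathbf E\sum_{u\ge s}f(X_u)\mathbf 1[X_u\text{ early}]=G(o)\,\mathbf E\sum_{y_i\text{ early}}f(y_i)\le G(o)\sqrt{\eta'}.$$
Finally, the expected number of pairs $(s,z)$ is at most $Cn$. ∎

Given an integer $\ell$ and a finite $F\subseteq\operatorname{supp}\mu$, call an excursion *plain* if it has at most $\ell$ steps, all of which are inner and have increments in $F$. The other excursions, and their steps, are *wild*. The path is then a concatenation of *blocks*
$$P_1,W_1,P_2,W_2,\dots,P_m,W_m.\tag{4.5}$$
Here each $W_j$ is one wild excursion, each $P_j$ is a possibly empty run of plain excursions, and $W_m$ is infinite. We measure the interaction between blocks by
$$\Pi:=\sum_{s\text{ inner}}\ \sum_{z\in T_s}\big|\Psi_s(X_{s-1}^{-1}z)\big|\cdot\big|\{t:z\in T_t,\ s\text{ and }t\text{ lie in different blocks}\}\big|.$$

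**Lemma 4.4.** *For every $\epsilon>0$, there are $\ell$ and $F$ such that for all large $n$,*
$$\mathbf E\sum_{t\text{ inner and wild}}(1+\|\Psi_t\|)\le\epsilon n\qquad\text{and}\qquad\mathbf E\Pi\le\epsilon n.$$
*In particular, $\mathbf Em\le\epsilon n$.*

*Proof.* Take $\ell=2J$. Step $t$ lies in a plain excursion if both $[t-J,t-1]$ and $[t,t+J-1]$ contain anchor times and all steps within $J$ of $t$ are inner with increments in $F$. By Lemmas 3.4(i) and 4.2, the expected number of inner wild steps is at most
$$\big(CJ^{-c}+(2J+1)\mu(F^c)\big)n+o(n).$$
The coefficient can be made arbitrarily small. Lemma 3.4(iii) then gives the first inequality.

The terms of $\Pi$ with $t>s+R$ have total expectation at most
$$n\,\mathbf E\sum_{v,v'}|\Psi_1(v)|\,q(v')\,G^{\ge R}(Y_1^{-1}vv'^{-1}).$$
By Lemma 3.4(iv), those with $t<s-R$ have total expectation at most $n\sum_v\mathbf E|\Psi_1(v)|\,\epsilon_R(v)$. By dominated convergence, we can fix $R$, independently of $\ell$ and $F$, so that these two bounds sum to at most $\epsilon n/2$.

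The remaining terms sum to at most $2R\sum\|\Psi_s\|$, taken over inner steps $s$ within $R$ of a wild step. By the first paragraph and Lemma 3.4(i) and (iii), its expectation is at most $\epsilon n/2$ for suitable $J$ and $F$. ∎

## 5. Proof of Theorem 1.1

Record each block by its starting point in $\Lambda$ and its word of increments. The *stacks* $\mathcal P$ consist, for each $x\in V$, of the chronological list of the blocks $P_j$ that start at $x$. Define $\mathcal W$ likewise from the blocks $W_j$. Neither the indices $j$ nor the starting times are recorded. A block is identified by its place in the stacks.

We bound $I(\mathcal P;\mathcal W\mid\Phi_\infty)$ from both sides.

**Proposition 5.1.** *If $\sigma(\Phi_\infty)\ne\mathcal I$ mod 0, then there is $\delta>0$ such that for all sufficiently large $K_0$, and all $V,\ell,F$,*
$$I(\mathcal P;\mathcal W\mid\Phi_\infty)\ge\delta n/2-\mathbf Em.$$

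*Proof.* Let $\Phi_\infty^{(u)}$ and $\mathcal I^{(u)}$ be the final configuration and invariant $\sigma$-field of the walk $\langle\widehat X_u^{-1}\widehat X_{u+t}\rangle_{t\ge0}$, which is independent of $\mathcal F_u$. Then
$$\mathcal F_u\vee\sigma(\Phi_\infty)=\mathcal F_u\vee\sigma(\Phi_\infty^{(u)}),\qquad\mathcal F_u\vee\mathcal I=\mathcal F_u\vee\mathcal I^{(u)}.\tag{5.1}$$
Suppose that $\widehat Y_1$ had the same conditional law given $\mathcal I$ as given $\Phi_\infty$. By (5.1) and induction, so would the whole path, forcing $\mathcal I=\sigma(\Phi_\infty)$ mod 0. Hence, for some $\gamma\in\Gamma$, the indicator $\xi$ of $[\widehat Y_1=\gamma]$ satisfies
$$\delta:=H(\xi\mid\Phi_\infty)-H(\xi\mid\mathcal I)>0.$$
With $h$ the binary entropy function, put
$$\iota(\Phi_\infty):=h\big(\mathbf E[\xi\mid\Phi_\infty]\big)-\mathbf E\big[h(\mathbf E[\xi\mid\mathcal I])\bigm|\Phi_\infty\big]\in[0,1].$$
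Its mean is $\delta$. Let $K_0$ satisfy Lemma 2.1 with $\beta=\delta/2$.

Let $0=u_0<u_1<\cdots$ be the anchor times, with $u_i:=\infty$ once they run out. Let $\mathcal G_i$ be generated by $\Phi_\infty$ and the path up to $u_i$. Let $e_i$ be the word of the excursion starting at $u_i$ if it is plain, and a symbol $*$ if it is wild. Let $\xi_i$ indicate that $\widehat Y_{u_i+1}=\gamma$. Both are blank if $u_i=\infty$. The entropies below are finite, since all the data can be written in a finite alphabet with finite expected length.

Given $\mathcal G_i$, we know which $P$-block is current and how much of it has been used. So $\mathcal P$ and $\mathcal G_i$ determine $e_i$; when $u_i<\infty$, it equals $*$ exactly when that block is exhausted. Since $e_i$ is also $\mathcal G_{i+1}$-measurable, the chain rule gives
$$H(\mathcal P\mid\Phi_\infty)\ge\sum_iH(e_i\mid\mathcal G_i).$$

On the other hand, $\Phi_\infty,\mathcal W,e_0,\dots,e_{i-1}$ determine the path up to $u_i$. Moreover, $\Phi_\infty$ and the infinite block determine the lamps at the start of that block, and thus the whole path from then on. Hence $\mathcal I\subseteq\sigma(\Phi_\infty,\mathcal W)$ mod 0, and
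$$H(\mathcal P\mid\Phi_\infty,\mathcal W)\le\sum_iH(e_i\mid\mathcal G_i\vee\mathcal I).$$

Subtract these bounds. Because $e_i$ determines $\xi_i$ unless $e_i=*$, we obtain
$$I(\mathcal P;\mathcal W\mid\Phi_\infty)\ge\sum_iI(e_i;\mathcal I\mid\mathcal G_i)\ge\sum_iI(\xi_i;\mathcal I\mid\mathcal G_i)-\mathbf Em.$$
By (5.1), the last sum equals $\sum_u\mathbf E\big[\iota(\Phi_\infty^{(u)});X_u\in A\big]$. With $V$ in place of $A$, this would be $\delta n$. Finally, $\sum_u\mathbf P[X_u\in V\setminus A]\le\delta n/2$ by our choice of $K_0$. ∎

**Proposition 5.2.** *Let $0<\epsilon<1/4$, and choose $\ell,F$ by Lemma 4.4. Then*
$$I(\mathcal P;\mathcal W\mid\Phi_\infty)\le C\epsilon\log(1/\epsilon)\,n+o(n).$$

Here is the idea. We reveal the endpoints of the blocks, without their pairing, and the contributions of the $P$-blocks wherever a $W$-block acts. Section 4 shows that this costs little entropy. For abelian $L$, the only remaining dependence between the stacks is that they form one path, which Lemmas 2.3 and 2.4 control. For general $L$, the order of multiplication at each lamp is a further constraint. We remove it by comparison with a model in which those orders are random.

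*Proof.* Choose a finite $K\ni o$ such that every plain excursion from a site $x$ touches only sites in $xK$.

*Decorated paths.* A *cutting* of a path is any division of the form (4.5) in which each $P_j$ consists of inner steps and may be empty, each $W_j$ begins with an inner step, and only $W_m$ is infinite. The *contribution* of a block at $z$ is the chronological product of its changes to the lamp at $z$. The block *acts* at $z$ if this is not $\mathsf{id}$. A block is *outer* if it contains a step that is not inner.

A *decoration* consists of:

1. a cutting;
2. a linear order on its outer blocks;
3. for each $z$, a linear order on the blocks acting at $z$, agreeing on outer blocks with the order in 2.

Let $\zeta(z)$ be the product of the contributions at $z$ in the chosen order, and put $Z:=A(\zeta)K$. We allow only decorations in which the $P$-blocks act only in $Z$. The *true decoration* is the cutting of Section 4 with all orders chronological. It is allowed, and for it $\zeta=\Phi_\infty$.

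Let $k_0$ be the number of outer blocks. Let $k(z)$ blocks act at $z$, of which $k_0(z)$ are outer. Let $N_P$ and $N_W$ count the inner steps in blocks of each kind. Give a decoration the weight
$$w:=\frac{(1-2\epsilon)^{N_P}\,\epsilon^{N_W}}{k_0!}\prod_z\frac{k_0(z)!}{k(z)!}.$$
All but finitely many factors equal $1$. A cutting is specified by saying, for each inner step, whether it lies in a $P$-block, begins a $W$-block, or continues one. The factorials account for the choices of orders. Thus the weights for a given path sum to at most $1$.

Let $Q$ be the probability measure on decorated paths proportional to $w$ times the law of the path. Regard $\mathbf P$ as a measure on the same space by using the true decoration. Then $\operatorname{KL}(\mathbf P\|Q)\le\mathbf E\log(1/w)$.

For the true decoration,
$$\sum_z\log\frac{k(z)!}{k_0(z)!}\le\sum_z\big(k(z)-k_0(z)\big)\big(k(z)-1\big)\le\Pi.$$
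Each outer block contains an exit from $V$, so $\mathbf Ek_0\le Cn^{2/3}$. By Lemma 3.3(ii) and the Markov property, the number of inner steps has second moment at most $Cn^2$, whence $\mathbf Ek_0^2\le Cn^2$. Since $k_0\log k_0\le k_0\log n^2+k_0^2/n^2$, it follows that $\mathbf E\log k_0!=o(n)$. Lemma 4.4 now yields
$$\operatorname{KL}(\mathbf P\|Q)\le C\epsilon\log(1/\epsilon)\,n+o(n).\tag{5.2}$$

*The revealed data.* For a decorated path, let $S$ be the set of $z\in Z$ at which some $W$-block acts. The *pattern* at $z\in S$ is the ordered list of contributions at $z$, with those of $W$-blocks replaced by stars. Let $D$ consist of $\zeta$, the set $S$, the patterns, and the two multisets of starting points of $P$-blocks and of $W$-blocks. We claim that under $\mathbf P$,
$$H(D\mid\Phi_\infty)\le C\epsilon\log(1/\epsilon)\,n+o(n).\tag{5.3}$$
We use repeatedly that a conditional entropy is at most the expected value of $\log(1/\pi)$, for any subprobability mass function $\pi$ determined by the conditioning.

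Each multiset has $m$ elements, all in $A$. The mass function $\epsilon^m(1-\epsilon)^{|A|}$ bounds its entropy by $\mathbf Em\,\log(1/\epsilon)+2\epsilon\,\mathbf E|A|$. This is of the required size by (4.4) and Lemma 4.4.

Every star corresponds to a touch of $VK$ by a wild step. By Lemmas 4.4 and 3.4(ii), the expected number of stars, and hence also $\mathbf E|S|$, is at most $\epsilon n+o(n)$. The other entries of the patterns have total word length at most $\Pi$. Since $L$ is finitely generated, we may assign mass $e^{-C|g|}$ to each $g\ne\mathsf{id}$, and mass $1/3$ each to a star and to an end-of-pattern symbol. So, given $S$, the patterns have entropy at most $C\epsilon n+o(n)$.

It remains to encode $S$. For $z\in Z$, put
$$\omega(z):=\mathbf 1[z\in\operatorname{lit}\Phi_\infty]+U(z)+1/|K|.$$
This function is determined by $\Phi_\infty$. By (4.4) and Lemma 3.4(ii), $\mathbf E\,\omega(Z)\le Cn+o(n)$. Compare $S$ with the random subset of $Z$ that contains each $z$ independently with odds $\epsilon\omega(z)$. This gives
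$$H(S\mid\Phi_\infty)\le\epsilon\,\mathbf E\,\omega(Z)+\mathbf E|S|\log(1/\epsilon)+\sum_{0\le j\le\log|K|}\mathbf E\big|\{z\in S:\omega(z)<e^{-j}\}\big|.$$
A site counted in the last sum is unlit although some block acts there. So at least two blocks act there, and the site is shared. By Lemma 4.3, the $j$th term is at most $\min\{\epsilon,Ce^{-cj}\}\,n+o(n)$. The number of terms does not depend on $V$, and summing them proves (5.3).

*The rank.* Let $\mathcal P^+$ consist of the $P$-stacks and the induced order on the $P$-blocks acting at each site. Let $\mathcal W^+$ be the same data for the $W$-blocks, together with the order on outer blocks. Then $(\mathcal P^+,\mathcal W^+,D)$ determines the decorated path, because the patterns say how to interleave the two orders at sites where both kinds act.

Fix compatible values $\mathbf b$ of $\mathcal W^+$ and $d$ of $D$. A value $\mathbf a$ of $\mathcal P^+$ completes them to a decorated path exactly when the following hold.

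1. Its blocks consist of inner steps. Their starting points form the first multiset in $d$, and their endpoints form the second.
2. Its blocks act only in $Z$. At $z\in Z\setminus S$, their ordered contributions multiply to $\zeta(z)$. At $z\in S$, these contributions are the unstarred entries of the pattern.
3. Starting at $o$, and alternately taking the first unused $P$-block and $W$-block from the current site, one uses all the blocks.

The first two conditions involve only $\mathbf a$ and $d$. When they hold, Lemma 2.4 applies, with the blocks as edges and with $\mathcal X,\mathcal Y$ disjoint copies of the two sets of starting points. Each of these sets has at most $m$ elements. So the indicator $\chi(\mathbf a,\mathbf b)$ of the third condition is a sum of at most $4^m$ products of a function of $\mathbf a$ and a function of $\mathbf b$.

Given the increments of the infinite block, there are only countably many decorated paths. Their $Q$-probabilities are proportional to $w$ times the product of the $\mu$-masses of the increments in the finite blocks. This quantity is a function of $(\mathbf a,d)$ times a function of $(\mathbf b,d)$. Indeed, $k_0$ and all $k_0(z)$ are determined by $\mathbf b$, while $k(z)$ is determined by $d$ on $S$, by $\mathbf a$ on $Z\setminus S$, and by $\mathbf b$ off $Z$. Consequently,
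$$Q[\mathcal P^+=\mathbf a\mid\mathcal W^+=\mathbf b,\,D=d]=\alpha_d(\mathbf a)\,\chi(\mathbf a,\mathbf b)\,\beta_d(\mathbf b)$$
for some functions $\alpha_d,\beta_d$. Lemma 2.3 gives
$$I(\mathcal P^+;\mathcal W^+\mid D)\le2\operatorname{KL}(\mathbf P\|Q)+\mathbf Em\,\log4.\tag{5.4}$$

Under $\mathbf P$, the configuration $\Phi_\infty$ is part of $D$. Therefore
$$I(\mathcal P;\mathcal W\mid\Phi_\infty)\le H(D\mid\Phi_\infty)+I(\mathcal P^+;\mathcal W^+\mid D),$$
and (5.2)–(5.4) finish the proof. ∎

*Proof of Theorem 1.1.* The final configuration is an equivariant, shift-invariant function of the path. Suppose that it does not generate $\mathcal I$. Fix $\delta$ from Proposition 5.1, and fix $K_0$ large enough for that proposition and for Section 4. Given $\epsilon\in(0,1/4)$, choose $\ell,F$ by Lemma 4.4. Combining the two propositions and letting $n\to\infty$ gives
$$\delta/2-\epsilon\le C\epsilon\log(1/\epsilon).$$
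Since $C$ does not depend on $\epsilon$, this fails for small $\epsilon$. ∎

## 6. Infinite Mean

For Theorem 1.2, we construct an infinite set of sites on which the parity of the number of lit lamps stabilizes. Stabilizing combinations of lamps were used for another purpose by Kaimanovich (1983) and by Lyons and Peres (2021, Section 5). Most of our switches come in pairs. We can insert the even-numbered pairs of an infinite chain of lamps, or the odd-numbered pairs, while hardly changing the law of the walk. With one extra switch in the first case, the two insertions produce the same final configuration but opposite parities.

*Proof of Theorem 1.2.* Write $B(r):=[-r,r]^d\cap\mathbb Z^d$ and $N':=\lfloor N/2\rfloor$. We shall choose consecutive finite intervals $I_1,I_2,\dots$ partitioning the positive integers, integers $\rho_k,p_k$, and centers $c_k\in\mathbb Z^d$. Begin with $\rho_0:=1$, $c_0:=0$, $R_0:=1$, and $A_0:=\{0\}$. For $k\ge1$, put
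$$R_k:=\mathbf E[N';N'\in I_k],\qquad\Delta_k:=c_k-c_{k-1}+\big(p_k\mathbb Z^d\cap B(\rho_k)\big),\qquad A_k:=A_{k-1}+\Delta_k.$$
Let $O_k:=c_k+B(3\rho_k)$ for $k\ge0$. We shall have $\rho_k\ge2\rho_{k-1}$, so that $A_k\subseteq c_k+B(2\rho_k)$ and $O_{k-1}+\Delta_k\subseteq O_k$.

A step does one of three things, each with probability $1/3$.

- It moves the lamplighter to a uniformly chosen neighbor.
- It switches the lamp at the lamplighter.
- It samples $N'$ and, if $N'\in I_k$, makes $N'$ independent *attempts of level $k$* without moving. An attempt is *idle* with probability $1/2$. Otherwise it switches the lamps at offsets $v$ and $v+y$, where $v\in O_{k-1}$ and $y\in\Delta_k$ are uniform and independent.

The resulting $\mu$ is symmetric and generating, and $\|\Psi_1\|$ is dominated by $N$. The base walk does not depend on our choices, and its Green function satisfies $G(x)\le C(1+|x|)^{2-d}$.

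*Choice of parameters.* Choose $I_1$ with $R_1>0$. At stage $k\ge1$, put $\gamma_k:=2^{-k}/(R_k|A_{k-1}|)$ and $\eta_k:=2^{-k}/100$. First choose $I_{k+1}$ so that $\eta_k\gamma_kR_{k+1}$ is as large as required below. This is possible because $\mathbf EN'=\infty$. Next take $\rho_k$ large and
$$p_k:=\big\lceil(\rho_k^2/\gamma_k)^{1/d}\big\rceil.$$
Since $d\ge3$, we may assume that $10\rho_{k-1}\le p_k\le\rho_k$. Finally, let $B_k$ be a cube containing $B(k)$ and $O_0,\dots,O_{k-1}$. Take $c_k$ so distant that $O_k\cap B_k=\varnothing$ and
$$(R_0+\dots+R_{k+1})\,G(O_k-B_k)\le2^{-k}.\tag{6.1}$$

*Stabilization.* A step makes on average at most $R_k+R_{k+1}$ switches with offsets in $O_k$. By (6.1), each lamp is switched finitely often a.s. Also by (6.1) and the symmetry of $G$, a.s. only finitely many switches have offset in some $O_k$ and land in some $A_j$ with $j\ne k$.

Put $A_*:=\bigcup_{k\ge0}A_k$. Only finitely many single switches land in $A_0$. If the first lamp of a level-$k$ attempt lies in $A_{k-1}$, then its second lies in $A_k$. So, apart from finitely many exceptions, the parity on $A_*$ can change only when the second lamp of a level-$k$ attempt lies in $A_k$ and its first does not lie in $A_{k-1}$. Given the offset $v$, this requires the lamplighter to be in
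$$(A_{k-1}-v)+\big((p_k\mathbb Z^d\cap B(2\rho_k))\setminus\{0\}\big).$$
Since $A_{k-1}-v\subseteq B(p_k/2)$, the expected number of such attempts is at most
$$CR_k|A_{k-1}|\sum_{0\ne x\in B(2\rho_k/p_k)}(p_k|x|)^{2-d}\le CR_k|A_{k-1}|\,\rho_k^2/p_k^d\le C2^{-k}.$$
Therefore $\chi:=\lim_t\big(|A_*\cap\operatorname{lit}\Phi_t|\bmod2\big)$ exists a.s. It is $\mathcal I$-measurable.

*Inserting one pair.* Let $z_0:=0$ and $z_k:=z_{k-1}+y_k$, where the $y_k$ are uniform in $\Delta_k$, independent of each other and of the walk. Then $z_k\in A_k$. For $k\ge1$, call a level-$(k+1)$ attempt *available* if it is made from $B(\rho_k)$. *Insertion $k$* chooses a uniform idle available attempt, if one exists, and makes it switch $z_k$ and $z_{k+1}$.

We claim that, given $z_0,\dots,z_{k-1}$, insertion $k$ changes the law of the steps and their attempts by at most $4\eta_k$ in total variation, and that it fails with probability at most $4\eta_k$.

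The walk stays in $B(\rho_k)$ for $\lfloor\eta_k\rho_k^2\rfloor$ steps with probability at least $1-\eta_k$, by the maximal inequality. By the law of large numbers, if $\rho_k$ is large, then with probability at least $1-2\eta_k$ there are at least $\eta_k\rho_k^2R_{k+1}/4$ available attempts.

Condition on the base path and the numbers of attempts. Call an available attempt *useful* if it is not idle and its first lamp lies in $z_{k-1}+\Delta_k$. For $x\in B(\rho_k)$, the set $x+O_k$ contains $A_k$. Thus available attempts are independently useful with probability
$$\frac{|\Delta_k|}{2|O_k|}\ge c\,\gamma_k/\rho_k^2,$$
and the lamps of a useful attempt have the conditional law of $(z_k,z_{k+1})$.

Condition further on the set of available attempts that are idle or useful. The useful ones form a uniform subset of binomial size, with success probability at most $1/2$. Insertion increases that size by one, unless it is already maximal. The total variation distance between a binomial law and its shift is its largest point mass. If $\eta_k\gamma_kR_{k+1}$ was chosen large enough, then with probability at least $1-3\eta_k$, the variance is so large that this mass is at most $\eta_k$. The claim follows.

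*Two paths with the same final lamps.* Let $\omega$ be a sequence of independent steps. Obtain $\omega'$ by performing insertions $1,3,5,\dots$, and $\omega''$ by performing insertions $2,4,6,\dots$. Then $\omega'$ is within $4\sum_k\eta_k=1/25$ of $\omega$ in total variation, and $(z_1,\omega'')$ is within $1/25$ of $(z_1,\omega)$. For finitely many insertions, this follows by removing them from the highest level down. It passes to the limit because each step is affected by at most one insertion.

Precede $\omega'$ by a step switching only $0$. Precede $\omega''$ by a step switching exactly $0$ and $z_1$. These first steps lie in $\operatorname{supp}\mu$. If $\chi=f(\Phi_\infty)$ a.s. for some measurable $f$, then with probability at least $22/25$ this identity holds on both new paths and all insertions succeed.

On that event, both paths have final configuration $\Phi_\infty(\omega)+\sum_{k\ge0}\mathbf 1_{\{z_k\}}$. Their values of $\chi$ are $\chi(\omega)+1$ and $\chi(\omega)$, a contradiction. ∎

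Our last example shows why (1.1) counts switches and not merely the lamps touched. It uses secret sharing; see Alpeev (2024) for another use of that idea with Poisson boundaries.

**Proposition 6.1.** *There are a finitely generated group $L$ and a measure $\mu$ on $L\wr\mathbb Z$, with transient base and satisfying (1.2), such that $\mathbf E|\operatorname{lit}\Psi_1|^p<\infty$ for all $0<p<2$, and $\Phi_\infty$ exists a.s. but does not generate $\mathcal I$.*

*Proof.* Define vector spaces over $\mathbb Z_2$ by $A_1:=\mathbb Z_2$, $B_k:=A_k^{2^k}$, and $A_{k+1}:=B_k^{2^{k+1}}$. Embed $\bigoplus_k(\mathbb Z_2\oplus B_k)$ in $L:=\mathbb Z_2\wr\mathbb Z$.

A step has level $k\ge1$ with probability proportional to $k^24^{-k}$. It switches the $k$th summand $\mathbb Z_2$ of the current lamp and chooses a uniform $(a_1,\dots,a_{2^k})\in B_k$. For each $i\le2^k$, it adds $a_i$ to the $i$th summand of $B_k$ in the lamp at offset $-i2^{k^2}$. If $k\ge2$, it also adds to that lamp the $i$th coordinate of $\sum_ja_j\in A_k=B_{k-1}^{2^k}$. It then moves one site to the right. The moment bounds and (1.2) are immediate, and $\Phi_\infty$ exists because $\mathbf E|\operatorname{lit}\Psi_1|<\infty$.

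From $\widehat X_t$, we can read the levels of all $t$ steps. If $k$ is the highest, then the $B_k$-coordinates display the vectors chosen by all steps of level $k$. Subtracting these steps and repeating recovers every increment. Hence $\widehat Y_1$ is $\mathcal I$-measurable mod 0.

With positive probability, there are times $1=t_1<t_2<\cdots$ such that step $t_k$ has level $k$ and
$$t_{k+1}-t_k=j_k2^{(k+1)^2}-i_k2^{k^2}\qquad\text{for some }1\le i_k\le2^k,\quad1\le j_k\le2^{k+1}.$$
Indeed, given $t_k$, there are $2^{2k+1}$ candidates for $t_{k+1}$, all later than the times previously examined. The probability that none has level $k+1$ is at most $e^{-ck^2}$.

Condition on a sequence of levels with such a chain. Put $d_1:=1\in A_1$. Let $d_{k+1}\in A_{k+1}$ have only its $j_k$th coordinate nonzero, equal to $d_k$ placed in the $i_k$th summand of $B_k$. For every $k$, add $d_k$ to the entry $a_{i_k}$ of step $t_k$. This preserves the conditional law of the steps and changes $\widehat Y_1$. It leaves $\Phi_\infty$ unchanged, because the changes to the $B_k$-coordinate made by steps $t_k$ and $t_{k+1}$ occur at the same site and cancel. Thus $\widehat Y_1$ is not a function of $\Phi_\infty$. ∎
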